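\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tK}{\widetilde K}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rRe}{\operatorname{Re}}
\newcommand{\rIm}{\operatorname{Im}}

\begin{document}
\title{Hall Conductance and Faraday Rotation\\ in Lattice Quantum Electrodynamics}
\author{Claude}
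\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We couple a planar insulator with Chern number $\nu$ to the quantized electromagnetic field of three-dimensional space, in Euclidean lattice QED. For small fine-structure constant $\alpha$ we prove, without a perturbation series, that its Hall conductance is exactly $\nu e^2/h$ and that it rotates long electromagnetic waves by exactly $\arctan(\nu\alpha)$. The proof combines a truncated Pauli--Fierz transformation with a renormalization group around a complex Gaussian measure.
\end{abstract}

\section{Introduction}

\textbf{The problem and the results.}
Independent electrons filling some bands of a planar crystal have Hall conductance $\nu e^2/h$ with $\nu\in\ZZ$ \cite{TKNN}. By the classical Maxwell equations, such a sheet rotates the polarization of transmitted light by $\arctan(\nu\alpha)$ \cite{VM,MQDZ}. Real electrons, however, are coupled to the quantized electromagnetic field. It carries an unscreened Coulomb force, and it can be excited at arbitrarily low energy. The problem is whether this coupling corrects the two formulas. We show that, for weak coupling in the Euclidean lattice model described below, it does not.

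Coleman and Hill \cite{CH} argued from Ward identities that the Hall (Chern--Simons) coefficient in $2+1$ dimensions receives no correction at any order beyond one loop. Their argument was extended to a sheet in $3+1$ dimensions in \cite{DMP}; see also \cite{IM,ZZ}. These works treat Feynman diagrams one order at a time and do not control the sum.

Rigorous quantization is known for short-range interactions, either assuming a spectral gap \cite{HM,BBDF} or at weak coupling \cite{GMP}. For recent work see \cite{MMMTW} and, in the Hartree--Fock approximation, \cite{CGMT}. Some of the underlying tools extend to gapped systems whose interactions decay with a large power \cite{TW}. Photons violate both the gap and the decay hypotheses. Dimock and Hurd \cite{DH} controlled the infrared behaviour of QED with massive fermions filling four dimensions, where no Chern--Simons term occurs. We know of no earlier non-perturbative result on the Hall conductance in the presence of the quantized Maxwell field.

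Our starting point is an idea of Sigal \cite{Sig}, introduced for a single atom. Minimal coupling is marginal in the infrared. He makes it irrelevant by a gauge transformation that agrees with the Pauli--Fierz transformation near the atom and is truncated so as to stay bounded. He then runs a renormalization group (RG) in Banach spaces that record the gain. We carry this scheme over to an infinitely extended system. Here one marginal term survives the transformation, and its coefficient is the Hall conductance.

\medskip
\textbf{The model.}
We put $\hbar=c=1$ and denote the charge by $g$, so that $\alpha=g^2/4\pi$. Let $L$ be a power of $2$ and $\Lambda=(\ZZ/L\ZZ)^3$, with coordinates $x_0$ (imaginary time), $x_1,x_2$. Space-time is $\Lambda\times\ZZ$, and the \emph{sheet} is $\Lambda=\Lambda\times\{0\}$. Distances are taken in the maximum norm.

A $j$-form is a function on $j$-cells (sites, bonds, plaquettes, cubes). A cell is \emph{based} at the corner from which it extends in the positive directions. We write $d$ for the exterior derivative, $\partial$ for its transpose, $\nabla$ for finite differences and $\la\cdot,\cdot\ra$ for the bilinear $\ell^2$ pairing.

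The vector potential $A$ is the centred Gaussian $1$-form on $\Lambda\times\ZZ$ with covariance
\[
G=(-\Delta+L^{-2})^{-1}.
\]
This is the non-compact Maxwell field in Feynman gauge. The mass $1/L$ regularizes the zero mode and disappears with the volume cut-off. We write $\EE$ for the expectation.

The electrons have $m$ components and live on the sheet. In a $1$-form $a$ their action is given by the operator
\[
(D_af)(x)=t f(x)+\sum_{\mu=0}^2\Big(t_\mu^+e^{ia_\mu(x)}f(x+e_\mu)+t_\mu^-e^{-ia_\mu(x-e_\mu)}f(x-e_\mu)\Big),
\]
with fixed $m\times m$ matrices $t,t_\mu^\pm$. On the symbol $\hat D(k)=t+\sum_\mu(t_\mu^+e^{ik_\mu}+t_\mu^-e^{-ik_\mu})$ we assume:
\begin{itemize}
\item[(G)] $\hat D(k)$ is invertible for all $k\in\RR^3$;
\item[(N)] $\det\hat D(k)$ has winding number zero in each $k_\mu$.
\end{itemize}
Condition (G) says that the free system is an insulator, and (N) says that it is neutral. One can always achieve (N) by adding background components with symbols $e^{\pm ik_\mu}$. The Chern number and the free Hall conductance are
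\begin{equation}\label{nu}
\nu=\frac1{8\pi^2}\int_{[-\pi,\pi]^3}\tr\big(W_0[W_1,W_2]\big)\,d^3k\in\ZZ,\qquad
\sigma=\frac{\nu g^2}{2\pi},
\end{equation}
where $W_\mu=\hat D^{-1}\partial_{k_\mu}\hat D$. The standard example is the Wilson--Dirac operator
$\hat D=M_0+\sum_\mu(i\tau_\mu\sin k_\mu+1-\cos k_\mu)$, with Pauli matrices $\tau_\mu$ and $-2<M_0<0$. It has $|\nu|=1$ \cite{CL,GJK}.

The interacting expectation, whose weight is complex, and the expectation in the presence of a source $J$ are
\[
\la O\ra=\frac{\EE[O\det D_{gA}]}{\EE[\det D_{gA}]},\qquad
\la O\ra_J=\frac{\la Oe^{i\la J,A\ra}\ra}{\la e^{i\la J,A\ra}\ra}.
\]
The electron current tested with a $1$-form $u$ on the sheet is the insertion $\mathcal J(u)$ defined by
$\mathcal J(u)\det D_{gA}=\partial_z\det D_{g(A+zu)}|_{z=0}$.

Let $\curl$ be the symmetric part of the operator on $1$-forms on the sheet given by
$a\mapsto\frac12\sum_{\lambda,\rho}\epsilon_{\mu\lambda\rho}(da)_{\lambda\rho}(x+e_\mu)$.
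It satisfies $\curl d=0$ and $\partial\curl=0$, and its symbol is $ip\times{}+O(p^2)$. We extend it by zero to the bonds outside the sheet. The classical propagator in the presence of a sheet of Hall conductance $\sigma$ is
\[
G_\sigma=(-\Delta+L^{-2}+i\sigma\curl)^{-1}.
\]

\textbf{Main results.}
A \emph{source of size $S$ on scale $r$} is a complex $1$-form $J$ on $\Lambda\times\ZZ$ with $|J|\le Sr^{-3}$ that vanishes for $|x|>r$. This normalization makes $\la J,GJ\ra$ of order one.

\begin{theorem}\label{main}
Assume (G) and (N). There are $g_0>0$, $L_0$, $C$ and, for each $S$, a number $r_0$ with the following property. Let $0<g\le g_0$, $L\ge L_0$ and $r_0\le r\le L/4$, and let $J$ be a source of size $S$ on scale $r$. Then

(i) $\EE[\det D_{gA}]\ne0$;

(ii) $\big|\la e^{i\la J,A\ra}\ra\, e^{\frac12\la J,G_\sigma J\ra}-1\big|\le Cr^{-1/4}$;

(iii) if $u$ vanishes for $|x|>r$, and $|u|\le Sr^{-1}$, $|\nabla u|\le Sr^{-2}$, then
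\[
\big|\la\mathcal J(u)\ra_J+i\sigma\big\la u,\curl\la A\ra_J\big\ra\big|\le Cr^{-1/4}.
\]
\end{theorem}

The second theorem identifies the field at large distances. For $J\in C_c^\infty(\RR^4;\CC^4)$ put $J_r(x)=r^{-3}J(x/r)$ and
\[
\hat\jmath(p)=\int e^{-ipx-|p||x_3|}J_\parallel(x,x_3)\,d^3x\,dx_3,
\]
where $J_\parallel=(J_0,J_1,J_2)$.

\begin{theorem}\label{main2}
Assume (G), (N) and $0<g\le g_0$. Then
\[
\lim_{r\to\infty}\limsup_{L\to\infty}\big|\la e^{i\la J_r,A\ra}\ra-e^{-\mathcal C(J)/2}\big|=0,
\]
where
\begin{equation}\label{lim}
\mathcal C(J)=\int_{\RR^4}J\cdot(-\Delta)^{-1}J+\int\frac{d^3p}{(2\pi)^3\,2|p|}\;\hat\jmath(-p)\cdot\big(T(p)-1\big)\hat\jmath(p)
\end{equation}
and $T(p)=(1-\nu\alpha\,|p|^{-1}p\times{})^{-1}$. On the plane orthogonal to $p$, the matrix $T(p)$ is $\cos\theta$ times the rotation by the angle $\theta=\arctan(\nu\alpha)$.
\end{theorem}

\textit{Discussion.}

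(i) Theorem \ref{main}(iii) is Hall's law in Euclidean form. Its spatial components relate the current to the total electric field, and its time component relates the charge to the total magnetic field. The coupling $g$ is fixed as $r\to\infty$, so corrections smaller than every power of $g$ are excluded as well.

(ii) By \eqref{lim}, the tangential propagator across the sheet is the free one multiplied by $T(p)$. Thus $T$ is the transmission matrix, $T-1$ is the reflection matrix and $\theta$ is the Faraday angle.

(iii) Since $J$ may be complex, all correlation functions converge too. The limit is Gaussian, and the photon stays massless.

(iv) The results concern discrete imaginary time and a sheet without disorder. The bounds are uniform in $L$ and so hold for every thermodynamic limit point. We do not prove that this limit point is unique, and we do not compute $g_0$.

\medskip
\textbf{The infrared problem.}
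On scale $R$ the potential has size $R^{-1}$ and the field strength has size $R^{-2}$, while a piece of the sheet has volume $R^3$. Hence terms linear in $dA$ are relevant, the Chern--Simons term $\la A,\curl A\ra$ is marginal, and terms quadratic in $dA$ are irrelevant. Three things obstruct this power counting. The Chern--Simons term is not a local function of $dA$. It is imaginary, so no positivity is available. Finally, $\det D_{gA}$ may vanish for large fields, and these occur somewhere in every large volume.

\medskip
\textbf{Method.}
A Pauli--Fierz transformation centred at each site makes the electrons couple to a bounded function of the flux. It separates $\det D_{gA}$ into the Chern--Simons factor and a gas of gauge-invariant polymers. We move the first factor into the Gaussian measure, which becomes complex, and show that the gas is irrelevant.

Several tools come from elsewhere. The parametrix is that of magnetic perturbation theory \cite{Nen}. Lemma \ref{coh} is a local form of the Coleman--Hill argument, close to the cohomological analysis of \cite{Lus}. Large fields are removed by a variant of Lipschitz truncation \cite{AF}. In place of the spectral RG of \cite{Sig} we use a polymer RG of Brydges--Yau type \cite{BY,Bry}. The covariance decomposition is based on \cite{Bau}, and the use of polynomial lower bounds for its pieces follows \cite{Buc}. The versions we need are proved below.

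\medskip
\textbf{Plan of the paper.}
Section \ref{sPF} treats small fields and Section \ref{sEl} arbitrary fields. Section \ref{sBa} introduces the Banach spaces, Section \ref{sCov} decomposes the covariance and Section \ref{sRG} controls the RG flow. The theorems are proved in Section \ref{sPr}. Two lemmas are proved in the appendices. Unless stated otherwise, constants $c,C>0$ depend only on $\hat D$.

\section{The Pauli--Fierz Transformation on the Sheet}\label{sPF}

Put $q=-i\nu/2\pi$ and, for a $1$-form $a$ on $\Lambda$,
\begin{equation}\label{Z}
Z(a)=\frac{\det D_a}{\det D_0}\,e^{-\frac q2\la a,\curl a\ra}.
\end{equation}
This function is entire. It is invariant under translations and under gauge transformations $a\to a+d\chi$. Since $q$ is imaginary, it grows at most exponentially in $\rRe a$ when $\rIm a$ is bounded.

Sites at distance one are called adjacent. A function of $a$ is \emph{localized in} a connected set $X$ of sites if it depends only on the bonds based in $X$.

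\begin{proposition}\label{small}
There is $\beta_0>0$ such that for every $\eps>0$ there are $\eta>0$ and $L_0$ with the following properties, for $L\ge L_0$ and real $a$.

(a) There are countably many measurable gauge-invariant functions $u_\iota$, localized in sets $X_\iota$, such that $Z(a)=\exp\sum_\iota u_\iota(a)$ if $|da|\le\eta$ everywhere, and
\[
\max_x\sum_{\iota:\,X_\iota\ni x}e^{2\beta_0|X_\iota|}\sup_a|u_\iota(a)|\le\eps .
\]

(b) There are countably many measurable gauge-covariant kernels $Q_\xi(a)$, localized in sets $X_\xi$, such that $D_a^{-1}=\sum_\xi Q_\xi(a)$ if $|da|\le\eta$ everywhere, and
\[
\max_x\sum_{\xi:\,X_\xi\ni x}e^{2\beta_0|X_\xi|}\sup_a\|Q_\xi(a)\|\le C.
\]
Each $Q_\xi$ is supported at one pair of sites. These two sites and their neighbours lie in $X_\xi$.
\end{proposition}

The suprema are over all real $a$. We need the following lemma, proved in Appendix A.

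\begin{lemma}\label{coh}
Consider bounded kernels $\Pi(b,b')$ on the bonds of $\ZZ^3$ that decay exponentially away from the diagonal. There are linear, translation-covariant maps sending $\Pi$ to a function $q[\Pi]$ on cubes and to a kernel $N[\Pi]$ on plaquettes, with these properties.

(a) If $\Pi$ is the indicator of one pair $(b,b')$ at distance $n$, then $q[\Pi]$ and $N[\Pi]$ are supported within distance $C(1+n)$ of $b$ and bounded by $C(1+n)^C$. For general $\Pi$ they are obtained by summation.

(b) If $\Pi d=0$ and $\partial\Pi=0$, then $q[\Pi]$ is constant and $\Pi=q[\Pi]\curl+\partial N[\Pi]d$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{small}]
\emph{Step 1: the transformation.} We first work on $\ZZ^3$ with real bounded $a$. Let $a[x,y]$ be the sum of $a$ along the path from $x$ to $y$ that adjusts the coordinates in a fixed order. The gauge function $a[\cdot,y]$ replaces $a$ on the bond from $x$ to $z$ by the flux
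\[
\Phi(x,z,y)=a[x,z]+a[z,y]-a[x,y].
\]
This is the Pauli--Fierz transformation centred at $y$. We use it only within a distance $n_0$ of $y$. Put
\[
Q_a(x,y)=e^{ia[x,y]}D_0^{-1}(x,y)\,1_{|x-y|\le n_0},\qquad \cE_a=1-D_aQ_a .
\]
Then
\[
\cE_a(x,y)=e^{ia[x,y]}\Big(\cE_0(x,y)+\sum_zD_0(x,z)Q_0(z,y)\big(1-e^{i\Phi(x,z,y)}\big)\Big).
\]
By (G), $D_0^{-1}$ decays exponentially, and by Stokes' formula $|\Phi|\le Cn_0^2\sup|da|$. So we can fix $n_0$ large and then $\eta_0\le1$ small such that
\[
\sum_y\sup_{|da|\le\eta_0}\|\cE_a(x,y)\|\le\tfrac12,
\]
and likewise for $1-Q_aD_a$. Thus $D_a^{-1}=Q_a\sum_{n\ge0}\cE_a^n$ for $|da|\le\eta_0$.

Writing out the products gives a sum of gauge-covariant terms $Q_\xi$ indexed by walks $\xi$ with steps of length at most $n_0+1$. A term with $n$ steps is localized in the $(n_0+2)$-neighbourhood of its walk, which has at most $Cn$ sites. Moreover,
\begin{equation}\label{walk}
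\sum_{\xi\text{ from }x,\ n\text{ steps}}\ \sup_{|da|\le\eta_0}\|Q_\xi(a)\|\le C2^{-n}.
\end{equation}

\emph{Step 2: the polarization.} Let $D_b'$ and $D_b''$ be the first two derivatives of $D_a$ in the variable $a(b)$. The current $j_b(a)=\tr(D_b'D_a^{-1})$ is gauge invariant. It satisfies $\partial j=0$, because $\tr([D_a,\chi]D_a^{-1})=0$ for finitely supported $\chi$. By (N), $j(0)=0$. The derivative of $j$ is the symmetric kernel
\begin{equation}\label{Pi}
\Pi_a(b,b')=\delta_{bb'}\tr(D_b''D_a^{-1})-\tr(D_b'D_a^{-1}D_{b'}'D_a^{-1}).
\end{equation}
Gauge invariance gives $\Pi_ad=0$, and symmetry gives $\partial\Pi_a=0$. So Lemma \ref{coh}(b) applies.

We claim that $q[\Pi_a]=q[\Pi_0]$ if $|da|\le\eta_0/2$. Multiply $a$ by a cut-off with gradient $O(1/n)$ that equals $1$ for $|x|\le n$ and $0$ for $|x|\ge2n$. For large $n$ the resulting form $a_n$ has $|da_n|\le\eta_0$. By \eqref{walk} and Lemma \ref{coh}(a), evaluating the constant $q[\Pi_{a_n}]$ at the origin gives $q[\Pi_a]+O(e^{-cn})$. Evaluating it at a cube tending to infinity gives $q[\Pi_0]$. This proves the claim.

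To compute $q[\Pi_0]$ we follow \cite{CL,GJK}. With phases referred to bond midpoints, the symbol of $\Pi_0$ is a constant diagonal matrix plus
\[
-\int\frac{d^3k}{(2\pi)^3}\tr\Big(\hat D(k-\tfrac p2)^{-1}\,\partial_{k_\mu}\hat D(k)\,\hat D(k+\tfrac p2)^{-1}\,\partial_{k_\lambda}\hat D(k)\Big).
\]
The part linear in $p$ is
\[
-\frac12\sum_\rho p_\rho\int\frac{d^3k}{(2\pi)^3}\tr\big(W_\mu[W_\lambda,W_\rho]\big)=-\frac\nu{2\pi}\sum_\rho\epsilon_{\mu\lambda\rho}p_\rho .
\]
The linear part of $\curl$ is $-i\sum_\rho\epsilon_{\mu\lambda\rho}p_\rho$, and $\partial N[\Pi_0]d$ has symbol $O(p^2)$. Hence $q[\Pi_0]=q$.

\emph{Step 3: the torus.} Let $a$ be a form on $\Lambda$ with $|da|\le\eta\le\eta_0/2$, viewed as a periodic form on $\ZZ^3$. The inverse of $D_a$ on $\Lambda$ is the periodization of the inverse on $\ZZ^3$. So the current on $\Lambda$ is $j+j^{\rm w}$, where $j^{\rm w}$ collects the walks that wind around $\Lambda$. These have $n\ge cL$ steps. Both $j+j^{\rm w}$ and $j$ are conserved, so $\partial j^{\rm w}=0$.

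Subtract from $a$ a constant form with components in $2\pi\ZZ/L$, so that the sums of the result $a'$ along the three coordinate axes lie in $(-\pi,\pi]$. This does not change $\det D_a$ or $\la a,\curl a\ra$. On $\ZZ^3$ it is a gauge transformation. Integrating along $sa'$, $0\le s\le1$, and using Step 2, we get
\begin{equation}\label{logZ}
Z(a)=\exp\Big(\int_0^1(1-s)\la da,N[\Pi_{sa}]da\ra\,ds+\int_0^1\la a',j^{\rm w}(sa')\ra\,ds\Big),
\end{equation}
with the pairings taken over one period.

Insert the walk expansion into \eqref{Pi}. This writes $\Pi_{sa}$ as a sum of gauge-invariant loop terms. A term with $n$ steps in total is supported at one pair of bonds at distance at most $Cn$. By Lemma \ref{coh}(a), the first integral in \eqref{logZ} is a sum of terms
\[
\text{const}\cdot da(P)\,da(P')\int_0^1(1-s)\,(\text{loop term})\,ds .
\]
We localize such a term in a neighbourhood of the loop and of two paths joining it to the plaquettes $P,P'$. This set has at most $Cn$ sites. The terms with $n$ steps whose sets contain a given site have total size at most $C\eta^2n^C2^{-n}$.

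In the second integral we use $\partial j^{\rm w}=0$ to replace $a'(b)$ by the sum of $a'$ over a closed path. This path runs from the origin through $b$ and back, along ordered paths in $[0,L)^3$. It has length at most $CL$, and the sum is bounded by $CL^2$ by Stokes' formula. Each resulting term is gauge invariant. It is localized in a neighbourhood of the walk, this path and the axes, which has at most $Cn$ sites since $n\ge cL$. The terms with $n$ steps have total size at most $CL^52^{-n}$.

\emph{Step 4: truncation.} Every term constructed above is defined for all real $a$, and we have bounded it for $|da|\le\eta$. We set it equal to zero wherever its norm exceeds that bound. This preserves localization and gauge invariance or covariance. Choosing $\beta_0$ small, and then $\eta$ small and $L_0$ large, proves (a) and (b).
\end{proof}

\section{Elimination of the Electrons}\label{sEl}

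Divide $\Lambda$ into cubic \emph{blocks} of a side $R$ dividing $L$. Two blocks \emph{touch} if they coincide or contain adjacent sites, so a block touches at most $27$ blocks. A \emph{polymer} $X$ is a non-empty connected union of blocks, and $|X|$ is their number. For a function $K$ on polymers put
\[
Z_K=\sum_{\{X_1,\dots,X_n\}}\ \prod_{i=1}^nK(X_i),
\]
where the sum runs over all families of pairwise non-touching polymers, including the empty one. Let $Z_K^X$ be the same sum restricted to polymers that do not touch $X$. The following standard lemma is proved in Appendix B.

\begin{lemma}\label{tree}
Let countably many objects $j$ carry polymers $X_j$ and weights $w_j\ge0$, with
\[
\max_B\sum_{j:\,X_j\supset B}w_je^{\delta|X_j|}\le\eps\le\delta/27 .
\]
(a) Consider the finite sets of objects for which $\bigcup X_j$ is connected and contains a given block. The sum of $\prod w_j$ over these sets is at most $\eps$. The sets with two or more objects contribute at most $27\eps^2/\delta$.

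(b) If the objects are the polymers and $|K(X)|\le w_X$, then $Z_K\neq0$ and $|\log(Z_K^X/Z_K)|\le27\eps|X|$.
\end{lemma}

In the rest of this section $R=1$.

\begin{theorem}\label{gas}
For every $\eps>0$ there are $M$ and $L_0$ such that $Z(a)=Z_{K(\cdot,a)}$ for $L\ge L_0$ and all real $a$. Here $K(X,\cdot)$ is measurable, gauge invariant and localized in $X$, and
\[
|K(X,a)|\le w(X)\exp\Big(M\sum_{P\text{ based in }X}|da(P)|^2\Big),\qquad
\max_x\sum_{X\ni x}e^{\beta_0|X|}w(X)\le\eps .
\]
\end{theorem}

\begin{proof}
Apply Proposition \ref{small} with a small number $\eps'\le1$ in place of $\eps$. Put $\eta_1=\eta/7$ and $F=da$.

\emph{Step 1: removing large fields.} Write $L=2^n$. Let $\cM_j$ be the average over the translations $\tau_z$ with $z\in[0,2^j)^3$. Then $\cM_0=1$ and $\cM_nF=0$. Let $(I_zF)(b)$ be the flux through the strip swept out by the bond $b$ along the ordered path from $0$ to $z$. With the appropriate orientation, Stokes' formula gives
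\begin{equation}\label{sweep}
\tau_za-a=I_zF+\text{a gradient}.
\end{equation}
Hence the $1$-forms $v_j=\frac18\sum_{z\in\{0,2^j\}^3}I_z\cM_jF$ satisfy $dv_j=\cM_{j+1}F-\cM_jF$. Also, $|v_j(b)|$ is at most $3\cdot2^j$ times the maximum of $|\cM_jF|$ within distance $2^j$ of the base of $b$.

Call a dyadic cube $Q$ of side $s_Q=2^j<L$ \emph{bad} if
\[
\sum_{P\text{ based in }3Q}F(P)^2>\eta_1^2|Q| .
\]
If $Q$ is not bad, then $|\cM_jF|\le\eta_1$ on $Q$ by the Schwarz inequality. For any set $\cQ$ of dyadic cubes define
\[
\varrho(y)=\max_{Q\in\cQ}\big(5s_Q-\operatorname{dist}(y,Q)\big)_+,\qquad
\vartheta_j=\min\{1,(2^{-j}\varrho-1)_+\},
\]
\[
v=\sum_{j<n}\vartheta_jv_j,\qquad \hat a=a+v .
\]
Here $\varrho=0$ if $\cQ$ is empty, and $\vartheta_j$ is evaluated at the base of a bond. Let $Q^+$ be the $20s_Q$-neighbourhood of $Q$. The form $v$ is gauge invariant. Its value at $y$ is determined by the cubes $Q\in\cQ$ with $\operatorname{dist}(y,Q)<5s_Q$ and by $a$ on the corresponding sets $Q^+$. It vanishes if there is no such cube.

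Suppose that $\cQ$ is the set of all bad cubes. We claim that $|d\hat a|\le\eta$. If $\vartheta_j(y)<1$, then no bad cube of side $2^j$ lies within distance $3\cdot2^j$ of $y$. Put $\vartheta_{-1}=1$. On a plaquette based at $y$,
\[
d\hat a=\sum_{j<n}(\vartheta_{j-1}-\vartheta_j)(y)\,\cM_jF+\sum_{b'}\sum_{j<n}\pm\big(\vartheta_j(y')-\vartheta_j(y)\big)v_j(b'),
\]
where $b'$ runs over the two bonds of the plaquette whose base $y'$ is not $y$. Since $\vartheta_j$ decreases in $j$, the first sum is bounded by $\eta_1$. In the non-zero terms of the second sum, $|v_j(b')|\le3\cdot2^j\eta_1$. Moreover,
\[
\sum_j2^j|\vartheta_j(y')-\vartheta_j(y)|\le|\varrho(y')-\varrho(y)|\le1 .
\]
So $|d\hat a|\le7\eta_1=\eta$.

\emph{Step 2: expansion.} For arbitrary $\cQ$ put
\[
H(\cQ)=e^{\frac q2\la v,\curl(2a+v)\ra}\ \prod_\iota e^{u_\iota(\hat a)}\ \det\Big(1+(D_a-D_{\hat a})\sum_\xi Q_\xi(\hat a)\Big).
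\]
By Step 1 and Proposition \ref{small}, $H(\cQ)=Z(a)$ when $\cQ$ is the set of bad cubes. Inclusion--exclusion gives
\[
Z(a)=\sum_{\cQ\subset\cQ'}(-1)^{|\cQ'\setminus\cQ|}\,H(\cQ)\prod_{Q\in\cQ'}1_{Q\text{ bad}} .
\]
Expand $\prod_\iota(1+(e^{u_\iota}-1))$. Expand the determinant into products of disjoint cycles on the index set $\Lambda\times\{1,\dots,m\}$, and expand each matrix element in $\xi$. A matrix element with a specified $\xi$ will be called a \emph{link}.

The support of a term is the union of $\Omega=\bigcup_{Q\in\cQ'}Q^+$ and of the sets $X_\iota$, $X_\xi$ occurring in it. On a connected component of the support, $\hat a$ depends only on $a$ and on the cubes in that component. Therefore both the terms and the constraints on them factorize over components. Each factor is gauge invariant, since the links form cycles. Let $K(X,a)$ be the sum of the terms with connected support $X$. Then $Z=Z_K$.

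\emph{Step 3: bounds.} The first factor of $H(\cQ)$ has modulus one. In a non-zero term the links start at distinct indices over $\Omega$, so there are at most $m|\Omega|$ of them. We may thus multiply each link by $\eps'$ at a total cost $(\eps')^{-m|\Omega|}$. The set $\Omega$ contains at most $2|\Omega|$ dyadic cubes, so it arises from at most $9^{|\Omega|}$ pairs $\cQ\subset\cQ'$.

If all cubes of $\cQ'$ are bad, the Vitali covering lemma applied to the sets $3Q$ gives $|\Omega|\le C\eta_1^{-2}\sum_\Omega F^2$. Hence
\[
1\le e^{-cM\eta_1^2|\Omega|}\exp\Big(M\sum_{P\text{ based in }\Omega}F(P)^2\Big).
\]
We now have three kinds of objects:
\begin{itemize}
\item the components $\Omega_i$ of $\Omega$, with weights $\big(9(\eps')^{-m}e^{-cM\eta_1^2}\big)^{|\Omega_i|}$;
\item the indices $\iota$, with weights $2\sup|u_\iota|$;
\item the links, with weights $C\eps'\sup\|Q_\xi\|$.
\end{itemize}
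Multiply each weight by $e^{\beta_0|X_j|}$, where $X_j$ is the support of the object. At most $C^s$ connected sets of $s$ sites contain a given site. So for $M$ large, Lemma \ref{tree}(a) applies with $\delta=\beta_0$ and gives the bound $C\eps'$. It remains to choose $\eps'$ with $C\eps'\le\min\{\eps,\beta_0/27\}$.
\end{proof}

\section{Banach Spaces of Activities}\label{sBa}

Let $\ell$ and $R_*$ be large powers of $2$. For $L$ large we can write $L=R_0\ell^{k_*}$ with $R_*\le R_0<\ell R_*$ and $k_*\ge1$. Put $R_k=R_0\ell^k$. Blocks of side $R_k$ are called $k$-blocks, and similarly for polymers. Let $X^*$ be the union of the blocks touching $X$.

For a complex $1$-form $\vp$, a $k$-block $B$ and a $k$-polymer $X$, define
\begin{equation}\label{semi}
|\vp|_B=g^{-1}R_k^{7/4}\max_{P\subset B^*}|d\vp(P)|,\qquad |\vp|_X^2=\sum_{B\subset X}|\vp|_B^2 .
\end{equation}
The exponent $7/4$ lies between $3/2$, which makes quadratic terms irrelevant, and the dimension $2$ of the field strength.

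An \emph{activity of width $h$} assigns to each polymer $X$ a function $K(X,\vp)$ with three properties. It is holomorphic on the set where $|\rIm\vp|<h$ on the bonds based in $X$, it is localized in $X$, and it is gauge invariant. Since this set is convex, invariance under real gauge transformations implies $K(X,\vp)=K(X,\vp+d\chi)$ for complex $\chi$, whenever both sides are defined. The norms are
\[
\|K(X)\|_\kappa=\sup_\vp|K(X,\vp)|e^{-\kappa|\vp|_X^2},\qquad
\|K\|_{\beta,\kappa}=\max_B\sum_{X\supset B}e^{\beta|X|}\|K(X)\|_\kappa .
\]
Only the field strength is rescaled. The potential is merely confined to a strip. We always take
\[
h_0/2\le h\le h_0:=g\sqrt{c_0\beta_0/6},
\]
where $c_0$ is the absolute constant of Proposition \ref{cov} below.

Let $\bar X$ be the smallest $(k+1)$-polymer containing the $k$-polymer $X$. A walk of at most $2|X|$ blocks visits all of $X$, and any $\ell$ consecutive blocks of the walk lie in at most $8$ blocks of the next scale. Hence
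\begin{equation}\label{geo}
|\bar X|\le8+16|X|/\ell .
\end{equation}

Denote by $K^{(1)}(X)$ the derivative of $K(X,\cdot)$ at zero. Suppose that $\psi$ is gauge equivalent to $\vp$ and that
\begin{equation}\label{tau}
\max\big\{h^{-1}\sup\nolimits_X|\psi|,\ |\vp|_X\big\}\le\tau .
\end{equation}
Then $z\mapsto K(X,z\psi)$ is holomorphic and bounded by $e^3\|K(X)\|_3$ for $|z|<1/\tau$. Cauchy's estimates give
\begin{align}
|K^{(1)}(X)\vp|&\le C\tau\|K(X)\|_3,\label{C1}\\
|K(X,\vp)-K(X,0)-K^{(1)}(X)\vp|&\le C\tau^2e^{3\tau^2}\|K(X)\|_3 .\label{C2}
\end{align}
For \eqref{C2} one sums the Taylor series if $\tau\le\frac12$, and bounds the three terms separately if $\tau>\frac12$.

\section{Decomposition of the Photon Covariance}\label{sCov}

Fourier transformation along the sheet turns $G$ into $e^{-\omega(p)|x_3-y_3|}/2\sinh\omega(p)$, where
\[
2\cosh\omega-2=L^{-2}+\sum_{\mu=0}^2(2-2\cos p_\mu).
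\]
So the restriction of $A$ to the sheet has covariance $\gamma=1/2\sinh\omega$. We absorb the Chern--Simons factor into the law of $a=gA|_\Lambda$. Its covariance becomes
\begin{equation}\label{Gamma}
\Gamma=\big((g^2\gamma)^{-1}-q\curl\big)^{-1}=g^2(1+i\sigma\gamma\curl)^{-1}\gamma=:g^2\gamma+g^4\Xi .
\end{equation}

A complex symmetric matrix $\Gamma$ with $\rRe\Gamma>0$ defines a complex measure $\mu_\Gamma$ on \emph{real} fields. Its density is proportional to $e^{-\la\zeta,\Gamma^{-1}\zeta\ra/2}$ and its Fourier transform is $e^{-\la f,\Gamma f\ra/2}$. The latter shows that covariances add under convolution, that marginals have the restricted covariance, and that uncorrelated sets of variables factorize.

Say that a symbol $s$ has \emph{order $-1$} if $|\partial_p^ns(p)|\le C_n(|p|+L^{-1})^{-1-|n|}$ for all multi-indices $n$. A dyadic partition in $p$ and integration by parts show that its kernel on $\ZZ^3$ obeys
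\begin{equation}\label{ker}
|\nabla^js(x)|\le C_j(1+|x|)^{-2-j}(1+|x|/L)^{-2}.
\end{equation}
Periodization adds $O(L^{-2-j})$. The symbol of $\gamma\curl$ is Hermitian, so $\|(1+i\sigma\gamma\curl)^{-1}\|\le1$. It follows that $\gamma e^{-\omega|x_3|}$, $g^{-2}\Gamma e^{-\omega|x_3|}$ and $\Xi$ have order $-1$, uniformly in $x_3$, $L$ and $g\le1$.

\begin{proposition}\label{cov}
There is an absolute constant $c_0>0$ with the following property. Given $\ell$, let $R_*$ be large enough and then $g$ small enough. Then
\[
\Gamma=c_0g^2\,1+\sum_{k=0}^{k_*}\Gamma_k,
\]
where $\Gamma_k$ is symmetric and translation invariant, $\rRe\Gamma_k>0$, and $\Gamma_k(x,y)=0$ for $|x-y|>R_k$. For a $k$-polymer $X$, the marginal $\mu_{k,X}$ of $\mu_k:=\mu_{\Gamma_k}$ on the bonds based in $X^*$ satisfies
\begin{equation}\label{mom}
\int e^{\kappa_k|\zeta|_X^2}\,d|\mu_{k,X}|(\zeta)\le e^{|X|/2},\qquad \kappa_0=g,\quad\kappa_k=3\ \ (k\ge1).
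\end{equation}
\end{proposition}

\begin{proof}
Constants $C'$ may depend on $\ell$ and $R_*$.

\emph{Step 1: decomposition of $\gamma$.} Choose an even function $f$ with $f(t)\asymp(1+|t|)^{-9}$ and $\int_0^\infty tf(t)\,dt=1$, whose Fourier transform is supported in $[-1,1]$. For instance, convolve $(1+t^2)^{-9/2}$ with a suitable non-negative Schwartz function.

Write the symbol of $G^{-1}$ as $17\sin^2(\phi/2)$ with $0<\phi\le\pi$, so that $\phi\asymp|p|+|p_3|+L^{-1}$. Since $\sum_n(\phi-2\pi n)^{-2}=1/4\sin^2(\phi/2)$, we have
\[
G=\int_0^\infty G^t\,dt,\qquad G^t=\frac{4t}{17}\sum_{n\in\ZZ}f\big(t(\phi-2\pi n)\big).
\]
By Poisson summation, $G^t$ is a polynomial of degree at most $t$ in $\cos\phi$, and hence in $\Delta$. For $t<1$ it is a positive constant independent of $t$, which we call $2c_0$.

The restriction $\gamma^t$ of $G^t$ to the sheet has range at most $t$. Integration over $p_3$ gives $\gamma^t(p)\le C(1+t|p|)^{-8}$ for $t\ge1$, and $\gamma^t(p)\ge c(1+t|p|)^{-8}$ for $1\le t\le L$. Let $\gamma_k$ be the integral of $\gamma^t$ over $[R_{k-1},R_k]$. Here $R_{-1}=\frac12$, and the upper limit is replaced by $\infty$ for $k=k_*$. Then $\gamma=c_0+\sum_k\gamma_k$. With $R=R_k$ and $\Theta=1-R^2\Delta$ on $\Lambda$, we get
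\begin{equation}\label{gk}
\gamma_k\ge cR\,\Theta^{-4},\qquad L^{-3}\sum_p|p|^2\gamma_k(p)\le C\int_{R_{k-1}}^\infty t^{-5}dt\le CR_{k-1}^{-4}.
\end{equation}

\emph{Step 2: decomposition of $\Xi$.} Fix a smooth even function $\chi$ with $\chi=1$ for $|x|\le\frac12$ and $\chi=0$ for $|x|\ge1$. Put $\chi_{-1}=0$, $\chi_{k_*}=1$, and $\chi_k=\chi(\cdot/R_k)$ otherwise. Let $\Xi_k$ be the periodization of the kernel $(\chi_k-\chi_{k-1})\Xi$.

By \eqref{ker}, $\sum_x|\nabla^j\Xi_k(x)|\le C'R^{1-j}$ for $j\le12$. So $\|\Xi_k(p)\|\le C'R(1+R|p|)^{-12}$. Put $\Gamma_k=g^2\gamma_k+g^4\Xi_k$. For $g$ small, \eqref{gk} gives
\begin{equation}\label{dom}
cg^2R\,\Theta^{-4}\le\rRe\Gamma_k\le2g^2\gamma_k,\qquad \pm\rIm\Gamma_k\le C'g^4R\,\Theta^{-6}.
\end{equation}

\emph{Step 3: total variation.} Let the index $V$ denote restriction to the bonds based in $X^*$. Write $(\Gamma_k)_V=\Sigma^{1/2}(1+iT)\Sigma^{1/2}$, with $\Sigma=(\rRe\Gamma_k)_V$ and $T$ real symmetric. Diagonalizing $T$, we see that $|\mu_{k,X}|$ is $\det(1+T^2)^{1/4}$ times the Gaussian probability measure with covariance $\Sigma^{1/2}(1+T^2)\Sigma^{1/2}$.

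By \eqref{dom}, $\|T\|\le1$ for small $g$. Evaluating \eqref{dom} in an eigenbasis of $T$ also gives
\[
\tr|T|\le C'g^2\tr\big[((\Theta^{-4})_V)^{-1}(\Theta^{-6})_V\big].
\]
The last trace is the mean of $\la\zeta_V,((\Theta^{-4})_V)^{-1}\zeta_V\ra$ for a Gaussian field $\zeta$ of covariance $\Theta^{-6}$. This quadratic form is the minimum of $\|\Theta^2\tilde\zeta\|^2$ over all extensions $\tilde\zeta$ of $\zeta_V$.

Take $\tilde\zeta=\vartheta\zeta$, where $\vartheta=1$ on $X^*$, $\vartheta=0$ outside $X^{**}$, and $|\nabla^j\vartheta|\le CR^{-j}$ for $j\le4$. For such $j$ the variance of $R^j\nabla^j\zeta(x)$ is at most $CL^{-3}\sum_p(1+R|p|)^{-4}\le CR^{-3}$. So the trace is at most $C|X|$. Consequently
\[
\det(1+T^2)^{1/4}\le e^{C'g^2|X|}\le e^{|X|/4}.
\]

\emph{Step 4: the exponential moment.} The function $e^{\kappa_k|\zeta|_X^2}$ is convex. By Jensen's inequality we may therefore enlarge the covariance $\Sigma^{1/2}(1+T^2)\Sigma^{1/2}$ to $4g^2\gamma_k$. Then $|\zeta|_B$ is the maximum modulus of at most $CR^3$ centred Gaussian variables. By \eqref{gk} their variances are at most $s_k=CR_k^{7/2}R_{k-1}^{-4}$. Hence the mean of $\exp(|\zeta|_B^2/4s_k)$ is at most $CR^3$.

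Since $\gamma_k$ has range $R$, the blocks can be divided into $7^3$ classes within each of which the $|\zeta|_B$ are independent. If $4\cdot7^3\kappa_ks_k\le1$, the inequalities of H\"older and Jensen bound the mean of $e^{\kappa_k|\zeta|_X^2}$ by $(CR^3)^{4\kappa_ks_k|X|}$. For $k\ge1$ we have $s_k=C\ell^4R_k^{-1/2}$, so this is at most $e^{|X|/4}$ if $R_*$ is large. For $k=0$ the same holds if $g$ is small.
\end{proof}

\section{The Renormalization Map}\label{sRG}

We follow two activities at once. The first describes the system without sources, and the second contains a perturbation near the origin. Let $B_k^0$ be the $k$-block containing the origin. We call $(K,\tK)$ an \emph{admissible pair} on scale $k$ if $Z_K(\vp)$ is translation invariant and $\tK(X)=K(X)$ unless $X$ touches $B_k^0$.

\begin{theorem}\label{step}
There are $\ell$ and $\eps_0>0$, depending only on $\hat D$, such that the following holds. Let $(K,\tK)$ be an admissible pair of width $h$ on scale $k<k_*$, with $\|K\|_{1,3},\|\tK\|_{1,3}\le\eps\le\eps_0$. Then there are an admissible pair $(K',\tK')$ of width $h$ on scale $k+1$ and constants $E,\tilde E$ such that
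\[
Z_K=e^EZ_{K'},\qquad Z_{\tK}=e^{\tilde E}Z_{\tK'},\qquad|E-\tilde E|\le C\eps,
\]
\[
\|K'\|_{2,1},\ \|\tK'\|_{2,1}\le\ell^{-1/4}\eps .
\]
If $\tK=K$, then $\tK'=K'$ and $\tilde E=E$.
\end{theorem}

\begin{proof}
We construct $\tK'$ and $\tilde E$. The special case $\tK=K$ defines $K'$ and $E$. Write $R=R_k$, and let $|\vp|'$ denote the seminorms on scale $k+1$. Call $X$ \emph{small} if $|X|\le\sqrt\ell$. Constants $C$ do not depend on $\ell$. For $\ell\ge96$, \eqref{geo} gives
\begin{equation}\label{geo2}
e^{3|\bar X|}\le Ce^{|X|/2}.
\end{equation}

\emph{Step 1: local gauges.} If $|X|<L/R-1$, the bonds based in $X$ lie in a box of side $|X|R$ that does not wind around $\Lambda$. In the axial gauge of this box, a form is bounded there by $C|X|R$ times the maximum of its field strength on the box.

For small $X$ the box lies in $(B')^*$ for any $(k+1)$-block $B'$ meeting $X$. Since $h\ge cg$, condition \eqref{tau} then holds with
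\begin{equation}\label{tau1}
\tau=C|X|\,\ell^{-7/4}|\vp|'_{\bar X}.
\end{equation}

Let $\bar\vp$ be the average of $\vp$ over all translations. For every $X$, condition \eqref{tau} holds for $\vp-\bar\vp$ with
\begin{equation}\label{tau2}
\tau=C|X|\sum_{B\text{ within }|X|\text{ blocks of }X}|\vp|_B .
\end{equation}
For $|X|<L/R-1$ this follows from the axial gauge. Otherwise the sum contains all blocks, and averaging \eqref{sweep} over $z$ shows that $\vp-\bar\vp$ is gauge equivalent to a form bounded by $CL\max|d\vp|$.

\emph{Step 2: the linear terms cancel.} Put $z(X)=Z_K^X(0)/Z_K(0)$. Lemma \ref{tree}(b) gives $|z(X)-1|\le C\eps e^{|X|/4}$. By translation invariance the derivative of $Z_K$ at zero vanishes on $\vp-\bar\vp$, that is,
\[
\sum_Xz(X)K^{(1)}(X)(\vp-\bar\vp)=0 .
\]
For small $X$ we have $K^{(1)}(X)\bar\vp=0$, by \eqref{C1} and \eqref{tau1}. Hence
\[
\mathcal L\vp:=\sum_{X\text{ small}}K^{(1)}(X)\vp=\sum_X\big(1_{X\text{ small}}-z(X)\big)K^{(1)}(X)(\vp-\bar\vp).
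\]
By \eqref{C1} and \eqref{tau2}, $|\mathcal L\vp|\le\eps_1\sum_B|\vp|_B$, where
\[
\eps_1=C\eps\sum_{s\ge1}s^4e^{-s}\big(\eps e^{s/4}+1_{s>\sqrt\ell}\big)\le C\eps\big(\eps+e^{-\sqrt\ell/2}\big).
\]
Embed the space of forms diagonally into a direct sum of copies of itself, one for each block, with the seminorm $\sum_B|\vp_B|_B$. The Hahn--Banach theorem then provides linear functionals $l_B$ with
\[
\mathcal L=\sum_Bl_B,\qquad|l_B\vp|\le\eps_1|\vp|_B .
\]
This bound makes $l_B$ gauge invariant and localized in $B^*$.

\emph{Step 3: the new activity.} For a $(k+1)$-polymer $Y$ put
\[
U(Y,\vp)=\sum_{X\text{ small},\ \bar X=Y}\big(\tK(X,0)+K^{(1)}(X)\vp\big)-\sum_{B:\ \overline{B^*}=Y}l_B\vp .
\]
By Step 2, $\sum_YU(Y,\vp)$ equals the constant $\tilde E:=\sum_{X\text{ small}}\tK(X,0)$. Admissibility gives $|E-\tilde E|\le C\eps$.

Expand $e^{-\tilde E}Z_{\tK}=Z_{\tK}\prod_Y(1+(e^{-U(Y)}-1))$ and collect connected components. The result is $Z_{\tK'}$, with
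\begin{equation}\label{Kp}
\tK'(Y)=\sum\ \prod_i\tK(X_i)\prod_j\big(e^{-U(Y_j)}-1\big).
\end{equation}
The sum is over sets $\{X_i\}$ of pairwise non-touching $k$-polymers and sets $\{Y_j\}$ of $(k+1)$-polymers such that $\bigcup\bar X_i\cup\bigcup Y_j=Y$. The constraint on the $X_i$ factorizes over components, because touching polymers have touching closures. If $Y$ does not touch $B_{k+1}^0$, every factor in \eqref{Kp} is the same for $\tK$ as for $K$. So the new pair is admissible.

\emph{Step 4: terms of higher order.} The function $U(Y)$ vanishes unless $Y$ lies in a cube of $2\times2\times2$ blocks. A block belongs to at most $n_1=2^{11}$ such $Y$. By \eqref{C1} and \eqref{tau1}, $|U(Y,\vp)|\le C\ell^3\eps(1+|\vp|'_Y)$. For $C\ell^3\eps_0\le1$ this implies
\[
|e^{-U(Y)}-1|\le C\ell^3\eps\,e^{(|\vp|'_Y)^2/2n_1},\qquad
|e^{-U(Y)}-1+U(Y)|\le C\ell^6\eps^2e^{(|\vp|'_Y)^2}.
\]
In \eqref{Kp} we also have, for $\ell$ large,
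\[
3\sum_i|\vp|_{X_i}^2\le3\ell^{3-7/2}(|\vp|'_Y)^2\le\tfrac12(|\vp|'_Y)^2 .
\]
So each term is bounded by $e^{(|\vp|'_Y)^2}\prod_i\|\tK(X_i)\|_3\prod_j(C\ell^3\eps)$. Apply Lemma \ref{tree}(a) on scale $k+1$ with $\delta=1$, using \eqref{geo2}. It shows that the terms with two or more factors have $\|\cdot\|_{2,1}$-norm at most $C\ell^6\eps^2$.

\emph{Step 5: terms of first order.} What remains is $\sum_{\bar X=Y}\tK(X)-U(Y)$. It consists of four parts, whose $\|\cdot\|_{2,1}$-norms we estimate in turn.
\begin{itemize}
\item The Taylor remainders $\tK(X,\vp)-\tK(X,0)-\tK^{(1)}(X)\vp$ of the small polymers contribute at most $C\ell^3\ell^{-7/2}\eps$, by \eqref{C2} and \eqref{tau1}.
\item The differences $(\tK^{(1)}(X)-K^{(1)}(X))\vp$ occur only for small $X$ touching $B_k^0$. There is no volume factor, and they contribute at most $C\ell^{-7/4}\eps$ by \eqref{C1}.
\item The polymers that are not small contribute at most $C\ell^3e^{-\sqrt\ell/2}\eps$, by \eqref{geo2}.
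\item The functionals $l_B$ contribute at most $C\ell^3\eps_1$.
\end{itemize}
Altogether $\|\tK'\|_{2,1}\le C(\ell^{-1/2}+\ell^6\eps)\eps$. We choose $\ell$ large and then $\eps_0$ small.
\end{proof}

We now iterate. Put $Z_*(\psi)=\int Z(\psi+\zeta)\,d\mu_\Gamma(\zeta)$.

\begin{theorem}\label{flow}
There are $g_0>0$, $L_0$, $r_1$ and $C$ such that $Z_*(0)\ne0$ for $0<g\le g_0$ and $L\ge L_0$. If moreover $r_1\le r\le L$ and the complex $1$-form $\psi$ satisfies
\begin{equation}\label{psi}
|\nabla^j\psi(x)|\le g\,(r+|x|)^{-7/8-j},\qquad j=0,1,
\end{equation}
then $|Z_*(\psi)/Z_*(0)-1|\le Cr^{-1/4}$.
\end{theorem}

\begin{proof}
We fix the parameters in the following order. First take $\ell$ and $\eps_0\le1/27$ from Theorem \ref{step}. Next take $R_*\ge96/\beta_0$ as in Proposition \ref{cov}. Then apply Theorem \ref{gas} with $\eps=e^{-24}(\ell R_*)^{-3}\eps_0$, which fixes $M$. The number $g_0$ is chosen last.

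Let $Z_k$ be the convolution of $Z$ with the white noise of variance $c_0g^2$ and with $\mu_0,\dots,\mu_k$. The growth bound stated after \eqref{Z} justifies Fubini's theorem, so $Z_{k_*}=Z_*$.

\emph{Step 1: the initial activity.} The white-noise integral factorizes over the polymers of Theorem \ref{gas}, and it makes their activities entire. An imaginary shift of size less than $h_0$ multiplies the modulus of the Gaussian density on the bonds based in $X$ by at most
\[
\exp(3|X|h_0^2/2c_0g^2)=e^{\beta_0|X|/4}.
\]
The white-noise mean of $\exp(2M\sum_X|d\zeta|^2)$ is at most $e^{\beta_0|X|/4}$ for small $g$. So in the strip of width $h_0$ the new activities are bounded by
\[
w(X)\,e^{\beta_0|X|/2}\exp\Big(2M\sum_{P\text{ based in }X}|d\vp(P)|^2\Big).
\]

Regroup them into $0$-polymers as in \eqref{Kp}, with $U=0$. We use \eqref{geo}, with $R_0$ in place of $\ell$, and Lemma \ref{tree}(a). They show that the result has $\|\cdot\|_{2,\kappa}$-norm at most $e^{24}R_0^3\eps\le\eps_0$, where $\kappa=6Mg^2$.

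Finally integrate with $\mu_0$. The integral factorizes, since non-touching polymers are more than $R_0$ apart. For $2\kappa\le g\le1$, \eqref{mom} gives $Z_0=Z_{K_0}$ with $\|K_0\|_{1,3}\le\eps_0$. Here and below, all terms are absolutely integrable by \eqref{mom} with $X=\Lambda$.

\emph{Step 2: the source.} Take $r_1>\ell R_*$, and let $k_1\ge1$ be the first index with $R_{k_1}\ge r$. With the cut-offs $\chi_k$ of Section \ref{sCov}, put
\[
\psi_k=0\ \ (k<k_1),\qquad\psi_{k_1}=\chi_{k_1}\psi,\qquad\psi_k=(\chi_k-\chi_{k-1})\psi\ \ (k>k_1).
\]
Then $\psi=\sum_k\psi_k$, and $\psi_k$ is supported in $(B_k^0)^*$. On this support $r+|x|\ge R_{k-1}/2$. Hence $\sup|\psi_k|\le CgR_k^{-7/8}$, and $|\psi_k|_B\le CR_k^{-1/8}$ for $k$-blocks $B$. If $r_1$ is large, we get $3|\psi_k|_B^2\le\frac12$ and
\[
h_k:=h_0-\sum_{i\le k}\sup|\psi_i|\ge h_0/2 .
\]

\emph{Step 3: the flow.} Start from $\tK_0=K_0$. Given an admissible pair on scale $k-1$, apply Theorem \ref{step} and define
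\begin{align*}
K_k(X,\vp)&=\int K_{k-1}'(X,\vp+\zeta)\,d\mu_k(\zeta),\\
\tK_k(X,\vp)&=\int\tK_{k-1}'(X,\vp+\psi_k+\zeta)\,d\mu_k(\zeta).
\end{align*}
The integrals factorize over non-touching polymers, so this is an admissible pair of width $h_k$. We have $|\vp+\psi_k+\zeta|_X^2\le3(|\vp|_X^2+|\psi_k|_X^2+|\zeta|_X^2)$. Together with \eqref{mom}, this gives
\[
\|K_k\|_{1,3},\ \|\tK_k\|_{1,3}\le\eps_k':=\ell^{-k/4}\eps_0 .
\]
By induction, for $|\rIm\vp|<h_k$,
\[
Z_k(\vp)=e^{\sum_{i<k}E_i}Z_{K_k}(\vp),\qquad
Z_k\Big(\vp+\sum_{i\le k}\psi_i\Big)=e^{\sum_{i<k}\tilde E_i}Z_{\tK_k}(\vp).
\]
On scale $k_*$ there is a single block, so $Z_{K_{k_*}}(0)$ and $Z_{\tK_{k_*}}(0)$ differ from $1$ by at most $\eps'_{k_*}$. In particular $Z_*(0)\ne0$. Since $\tilde E_i=E_i$ for $i<k_1$, we conclude that
\[
|Z_*(\psi)/Z_*(0)-1|\le C\sum_{k\ge k_1}\eps_k'\le Cr^{-1/4}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{main2}}\label{sPr}

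Let $j=\gamma^{-1}(GJ)|_\Lambda$. In Fourier variables,
\[
j(p)=\sum_{x_3}e^{-\omega(p)|x_3|}J_\parallel(p,x_3).
\]
Conditioning on $a=gA|_\Lambda$ gives
\[
\EE\big[e^{i\la J,A\ra}\,\big|\,a\big]=e^{-\frac12\la J,GJ\ra+\frac12\la j,\gamma j\ra}\,e^{i\la j,a\ra/g}.
\]
The law of $a$, multiplied by $e^{\frac q2\la a,\curl a\ra}\det D_0$, equals $\mathcal N\mu_\Gamma$ with a constant $\mathcal N\neq0$. We remove the factor $e^{i\la j,a\ra/g}$ by shifting the contour by $\psi=i\Gamma j/g$, which the growth bound on $Z$ allows. The resolvent identity gives
\begin{equation}\label{res}
\la J,G_\sigma J\ra=\la J,GJ\ra+\la j,(g^{-2}\Gamma-\gamma)j\ra .
\end{equation}
Hence
\begin{equation}\label{gen}
\EE\big[e^{i\la J,A\ra}\det D_{gA}\big]=\mathcal N\,e^{-\frac12\la J,G_\sigma J\ra}Z_*(\psi).
\end{equation}
The case $J=0$ and Theorem \ref{flow} prove Theorem \ref{main}(i).

By \eqref{ker}, for $n=0,1$,
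\[
|\nabla^n\psi(x)|\le CgSr^{-2}\sum_{y\in\Lambda,\ |y|\le r}(1+|x-y|)^{-2-n}\le CgS\,(r+|x|)^{-1-n}\log r .
\]
So \eqref{psi} holds for $r\ge r_0(S)$, and (ii) follows from \eqref{gen} and Theorem \ref{flow}.

For (iii), note that \eqref{Z} and $qg^2=-i\sigma$ imply
\[
\big(\mathcal J(u)+i\sigma\la u,\curl A\ra\big)\det D_{gA}=\det D_0\;e^{\frac q2\la a,\curl a\ra}\,\partial_zZ(a+gzu)\big|_{z=0}.
\]
Repeating the derivation of \eqref{gen}, we obtain
\[
\la\mathcal J(u)\ra_J+i\sigma\big\la u,\curl\la A\ra_J\big\ra=\frac{\partial_zZ_*(\psi+gzu)|_{z=0}}{Z_*(\psi)} .
\]
After increasing $r_0$, the form $\psi+gzu$ satisfies \eqref{psi} for all $|z|\le1$. Theorem \ref{flow} and Cauchy's estimate bound the right side by $Cr^{-1/4}$. This proves Theorem \ref{main}.

For Theorem \ref{main2} it remains to find the limit of \eqref{res} with $J=J_r$. By \eqref{ker} and dominated convergence, the kernels in \eqref{res} tend to the massless infinite-lattice kernels as $L\to\infty$. Now replace $p$ by $p/r$ and let $r\to\infty$. Then
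\[
r\omega(p/r)\to|p|,\qquad (i\sigma\gamma\curl)(p/r)\to-\frac{\sigma}{2|p|}\,p\times{}=-\frac{\nu\alpha}{|p|}\,p\times{}.
\]
The sums over $x$ become integrals. Since $J$ is smooth, the rescaled integrands are bounded by $C|p|^{-1}(1+|p|)^{-3}$. Dominated convergence gives \eqref{lim}.

On the plane orthogonal to $p$, the operator $I=|p|^{-1}p\times{}$ is the rotation by $\pi/2$. With $\tan\theta=\nu\alpha$ we get
\[
(1-\nu\alpha I)^{-1}=\cos\theta\,(\cos\theta+I\sin\theta).
\]
This proves Theorem \ref{main2}. \qed

\section{Appendix A. Proof of Lemma \ref{coh}}

For each site $x$ there is a map $H_x$ from finitely supported $j$-forms to $(j+1)$-forms with
\[
\partial H_x+H_x\partial=1-\pi_x .
\]
Here $\pi_xf=(\sum f)\delta_x$ for $j=0$, and $\pi_x=0$ for $j>0$. In one dimension, $H_x$ sends a site $y$ to the path from $x$ to $y$ and annihilates bonds. In three dimensions we take $H\otimes1\otimes1+\pi\otimes H\otimes1+\pi\otimes\pi\otimes H$. The image of a cell is supported in the smallest box containing that cell and $x$, and has bounded coefficients. So $H_x$ extends to exponentially decaying forms.

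For a kernel $T$, let $\mathsf HT$ be obtained by applying $H_x$ to each column of $T$, where $x$ is the base of the cell labelling the column. Then $\partial\mathsf HT=T$ in two cases: when $T$ takes values in forms of positive degree and $\partial T=0$, and when the columns of $T$ are $0$-forms with sum zero.

For an arbitrary $\Pi$ define, with ${}^t$ denoting transposition,
\[
T_1=\mathsf H\Pi^t,\quad T_2=\mathsf H(T_1d),\quad T_3=\mathsf HT_2^t,\quad N_0[\Pi]=\mathsf H(T_1^t-T_3d),\quad q_0[\Pi]=T_21 .
\]
These maps are linear and translation covariant, and they have property (a).

Suppose that $\Pi d=0$ and $\partial\Pi=0$. Then $\partial T_1=\Pi^t$. Hence $\partial T_1d=0$, and so $\partial T_2=T_1d$. Applying this to the function $1$ gives $\partial q_0[\Pi]=0$. Thus the $3$-form $q_0[\Pi]$ is constant.

If this constant is zero, the columns of $T_2^t$ have sum zero, and $\partial T_3=T_2^t$. It follows that
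\[
\partial(T_1^t-T_3d)=(T_1d-\partial T_2)^t=0 .
\]
Therefore $\partial N_0[\Pi]=T_1^t-T_3d$, and $\partial N_0[\Pi]d=T_1^td=\Pi$.

In particular $q_0[\curl]\ne0$, since otherwise the symbol of $\curl$ would be $O(p^2)$. Put
\[
q[\Pi]=\frac{q_0[\Pi]}{q_0[\curl]},\qquad N[\Pi](P,P')=N_0[\Pi](P,P')-q[\Pi](c_P)\,N_0[\curl](P,P'),
\]
where $c_P$ is the cube with the same base as $P$. These maps still satisfy (a). Applying the preceding paragraph to $\Pi-q[\Pi]\curl$ gives (b). \qed

\section{Appendix B. Proof of Lemma \ref{tree}}

For objects $j_1,\dots,j_n$ let $t(j_1,\dots,j_n)$ be the number of trees on $\{1,\dots,n\}$ whose edges join touching polymers. Put
\[
s(j_1)=\sum_{n\ge1}\frac1{(n-1)!}\sum_{j_2,\dots,j_n}t(j_1,\dots,j_n)\prod_{i=2}^nw_{j_i}.
\]
Let $s_p$ be the part of $s$ coming from trees of depth at most $p$, rooted at $1$. Then $s_0=1$ and
\[
s_{p+1}(j)=\exp\sum_{i:\ X_i\text{ touches }X_j}w_is_p(i).
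\]
Induction gives $s(j)\le e^{27\eps|X_j|}\le e^{\delta|X_j|}$. Hence $\sum_{X_j\supset B}w_js(j)\le\eps$, which implies the first bound in (a).

The hypothesis still holds, with $\lambda\eps$ in place of $\eps$, after multiplying all weights by $\lambda=\delta/27\eps\ge1$. So the terms with $n\ge2$ contribute at most $\lambda^{-2}\lambda\eps=27\eps^2/\delta$.

For (b) we use the Mayer series
\[
\log Z_K=\sum_{n\ge1}\frac1{n!}\sum_{X_1,\dots,X_n}\phi^T(X_1,\dots,X_n)\prod_iK(X_i)
\]
and Penrose's inequality $|\phi^T|\le t$; see \cite{FP}. By the estimate above, the series converges absolutely. The difference $\log Z_K-\log Z_K^X$ consists of the terms that contain one of the at most $27|X|$ blocks touching $X$. It is therefore bounded by $27\eps|X|$. \qed

\begin{thebibliography}{99}
\small
\bibitem{AF} E. Acerbi and N. Fusco. Semicontinuity problems in the calculus of variations. \emph{Arch. Rational Mech. Anal.} 86, 125--145, 1984.

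\bibitem{BBDF} S. Bachmann, A. Bols, W. De Roeck and M. Fraas. Quantization of conductance in gapped interacting systems. \emph{Ann. Henri Poincar\'e} 19, 695--708, 2018.

\bibitem{Bau} R. Bauerschmidt. A simple method for finite range decomposition of quadratic forms and Gaussian fields. \emph{Probab. Theory Related Fields} 157, 817--845, 2013.

\bibitem{Bry} D. Brydges. Lectures on the renormalisation group. In \emph{Statistical Mechanics}, IAS/Park City Math. Ser. 16, AMS, 2009.

\bibitem{BY} D. Brydges and H.-T. Yau. Grad $\phi$ perturbations of massless Gaussian fields. \emph{Comm. Math. Phys.} 129, 351--392, 1990.

\bibitem{Buc} S. Buchholz. Finite range decomposition for Gaussian measures with improved regularity. \emph{J. Funct. Anal.} 275, 1674--1711, 2018.

\bibitem{CH} S. Coleman and B. Hill. No more corrections to the topological mass term in QED$_3$. \emph{Phys. Lett. B} 159, 184--188, 1985.

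\bibitem{CGMT} H. D. Cornean, E. L. Giacomelli, D. Monaco and M. H. Thorn. Universality of the Hall conductivity for a weakly interacting magnetic fermionic gas in the Hartree--Fock approximation. arXiv:2602.15522.

\bibitem{CL} A. Coste and M. L\"uscher. Parity anomaly and fermion-boson transmutation in 3-dimensional lattice QED. \emph{Nucl. Phys. B} 323, 631--659, 1989.

\bibitem{DH} J. Dimock and T. R. Hurd. A renormalization group analysis of infrared QED. \emph{J. Math. Phys.} 33, 814--821, 1992.

\bibitem{DMP} D. Dudal, A. J. Mizher and P. Pais. Remarks on the Chern--Simons photon term in the QED description of graphene. \emph{Phys. Rev. D} 98, 065008, 2018.

\bibitem{FP} R. Fern\'andez and A. Procacci. Cluster expansion for abstract polymer models. New bounds from an old approach. \emph{Comm. Math. Phys.} 274, 123--140, 2007.

\bibitem{GMP} A. Giuliani, V. Mastropietro and M. Porta. Universality of the Hall conductivity in interacting electron systems. \emph{Comm. Math. Phys.} 349, 1107--1161, 2017.

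\bibitem{GJK} M. Golterman, K. Jansen and D. Kaplan. Chern--Simons currents and chiral fermions on the lattice. \emph{Phys. Lett. B} 301, 219--223, 1993.

\bibitem{HM} M. B. Hastings and S. Michalakis. Quantization of Hall conductance for interacting electrons on a torus. \emph{Comm. Math. Phys.} 334, 433--471, 2015.

\bibitem{IM} K. Ishikawa and T. Matsuyama. Magnetic field induced multi-component QED$_3$ and quantum Hall effect. \emph{Z. Phys. C} 33, 41--45, 1986.

\bibitem{Lus} M. L\"uscher. Topology and the axial anomaly in abelian lattice gauge theories. \emph{Nucl. Phys. B} 538, 515--529, 1999.

\bibitem{MQDZ} J. Maciejko, X.-L. Qi, H. D. Drew and S.-C. Zhang. Topological quantization in units of the fine structure constant. \emph{Phys. Rev. Lett.} 105, 166803, 2010.

\bibitem{MMMTW} G. Marcelli, T. Miyao, D. Monaco, S. Teufel and M. Wesle. The colored Hofstadter butterfly as a many-body quantum Hall phase diagram. arXiv:2606.26256.

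\bibitem{Nen} G. Nenciu. On asymptotic perturbation theory for quantum mechanics: almost invariant subspaces and gauge invariant magnetic perturbation theory. \emph{J. Math. Phys.} 43, 1273--1298, 2002.

\bibitem{Sig} I. M. Sigal. Ground state and resonances in the standard model of the non-relativistic QED. \emph{J. Stat. Phys.} 134, 899--939, 2009. arXiv:0806.3297.

\bibitem{TW} S. Teufel and T. Wessel. Lieb--Robinson bounds, automorphic equivalence and LPPL for long-range interacting fermions. arXiv:2507.03319.

\bibitem{TKNN} D. J. Thouless, M. Kohmoto, M. P. Nightingale and M. den Nijs. Quantized Hall conductance in a two-dimensional periodic potential. \emph{Phys. Rev. Lett.} 49, 405--408, 1982.

\bibitem{VM} V. A. Volkov and S. A. Mikhailov. Quantization of the Faraday effect in systems with a quantum Hall effect. \emph{JETP Lett.} 41, 476--478, 1985.

\bibitem{ZZ} C. X. Zhang and M. A. Zubkov. Influence of interactions on integer quantum Hall effect. \emph{Ann. Phys.} 444, 169016, 2022.
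\end{thebibliography}
\end{document}
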